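\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\adv}{adv}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\cyc}{cyc}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\yes}{\ensuremath{\mathsf{YES}}}
\newcommand{\no}{\ensuremath{\mathsf{NO}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{remark}[lemma]{Remark}

\title{Approximating Maximum Matching Is Almost as Hard as Computing It:\\ Quantum Queries, Communication, and Streaming}
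\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Behnezhad, Roghani, and Rubinstein [STOC'24] proved that a classical algorithm needs almost quadratically many queries to estimate the size of a maximum matching within $\epsilon n$. Their proof tracks the subgraph that the algorithm has explored. It does not apply to quantum algorithms, communication protocols, or streaming algorithms, which can all touch the entire input at once.

\smallskip
We prove almost optimal lower bounds in each of these models. For every $\delta>0$, estimating the matching size within $n/\polylog n$ takes $n^{3/2-\delta}$ quantum adjacency matrix queries. On bipartite graphs of maximum degree three, it takes $n^{1-\delta}$ quantum adjacency list queries, $n^{1-\delta}$ qubits of two-party communication in any number of rounds, and $n^{1-\delta}/p$ space in $p$ streaming passes. The query and communication bounds match the cost of the \emph{exact} problem up to a factor of about $n^{\delta}$. Our accuracy is inverse polylogarithmic rather than constant; for graphs of bounded degree this cannot be avoided.
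\end{abstract}

\section{Introduction}

Approximation is the usual way to make the maximum matching problem cheaper on large graphs. The weakest useful goal is to estimate the size $\mu(G)$ of a maximum matching in an $n$-vertex graph $G$ up to an additive error of $\epsilon n$. We ask how much this relaxation saves. In particular, can it save a fixed power of $n$, at the price of a factor $\poly(1/\epsilon)$?

\paragraph{Related work:} For classical queries the answer is no. Bhattacharya, Kiss, and Saranurak \cite{BKS23} gave an estimator with $n^{2-\Omega_\epsilon(1)}$ queries. Behnezhad, Roghani, and Rubinstein \cite{BRR24} showed that for every $\delta>0$, some constant $\epsilon>0$ forces $n^{2-\delta}$ adjacency list queries. Azarmehr, Behnezhad, Roghani, and Rubinstein \cite{ABRR25} proved the same for the adjacency matrix. On bipartite graphs of maximum degree $\Delta$, Cohen and Roghani \cite{CR26} need only $(2\Delta)^{O(1/\epsilon)}$ queries, matching a lower bound of \cite{BRR23}.

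In stronger models, it is the exact problem that is well understood. A maximum matching can be found with $\widetilde O(n^{3/2})$ quantum adjacency matrix queries \cite{LRLT26}. Two parties who split the edges of a bipartite graph can find one with $\widetilde O(n)$ bits of communication \cite{BBEMN22}. For estimation, we know of no comparable lower bound in either model. In the two-party model with unrestricted rounds, the direct reduction from set disjointness gives only $\Omega(1/\epsilon)$ bits. The streaming lower bounds of \cite{BS15,AKSY20,AN21} apply to a single pass, or to a number of passes that depends only on $\epsilon$.

\paragraph{Our contribution:} We show that the answer is no in all of these models.

\begin{tcolorbox}
\begin{theorem}[\textbf{Main Result}]\label{thm:main}
For every $\delta>0$ there is a constant $C$ such that the following holds for all large $n$. Estimating $\mu(G)$ within $n/\log^C n$, with probability at least $2/3$, for an $n$-vertex bipartite graph $G$ requires
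\begin{enumerate}
\item[(i)] $n^{3/2-\delta}$ quantum queries to the adjacency matrix;
\item[(ii)] $n^{1-\delta}$ quantum queries to the adjacency lists, even if $G$ has maximum degree $3$;
\item[(iii)] $n^{1-\delta}$ qubits of communication between two parties who split the edges, even if $G$ has maximum degree $3$, the number of rounds is unrestricted, and the parties share entanglement.
\end{enumerate}
\end{theorem}
\end{tcolorbox}

A $p$-pass streaming algorithm with $S$ bits of memory gives a protocol with $2pS$ bits, so (iii) implies $pS=\Omega(n^{1-\delta})$ for \emph{every} $p$. It also gives a lower bound of $n^{1-\delta}/\polylog n$ in any query model whose queries the two parties can answer with $\polylog n$ bits, such as cut queries. No algorithm saves a fixed power of $n$ over the exact bounds while depending polynomially on $1/\epsilon$. The same holds for a quasi-polynomial dependence.

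All three parts follow from one statement about polynomials, Lemma~\ref{lem:main}. It gives two distributions whose matching sizes differ by $n/\polylog n$, and which no bounded polynomial of degree $n^{1-\delta}$ can tell apart.

\paragraph{What we do not prove:} Unlike \cite{BRR24}, we do not reach a constant $\epsilon$. In (ii) and (iii) this is impossible: the estimator of \cite{CR26} makes $n^{o(1)}$ queries on these graphs whenever $\epsilon=\omega(1/\log n)$, and two parties can simulate each query with $O(\log n)$ bits. So the accuracy there is optimal up to the value of $C$. We leave open whether (i) holds for a constant $\epsilon$. We also do not determine how the classical exponent depends on $\epsilon$.

\paragraph{Paper organization:} Section~\ref{sec:tech} outlines the proof. Sections~\ref{sec:prelim} and~\ref{sec:table} collect tools and parameters. Section~\ref{sec:input} builds the hard distributions, Section~\ref{sec:indist} shows that polynomials cannot distinguish them, and Section~\ref{sec:models} derives Theorem~\ref{thm:main}.

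\subsection{Further Related Work: Sources of Our Tools}

The plan of hiding each level of a construction inside the next is due to \cite{BRR24}. Recursive amplification of approximate degree up to $n^{1-\delta}$ goes back to Bun and Thaler \cite{BT17}. Kapralov, Mitrovi\'c, Norouzi-Fard, and Tardos \cite{KMNT20} fool matching estimators by matching moments of local statistics. Our ``leaks'' play a role like that of the delusive vertices of \cite{BRR23}. Layered graphs that hide their wiring appear in the streaming lower bounds of \cite{CKPSSY21,AS23}. Treating the number of components as the variable of a polynomial follows \cite{AS04,ACL11,Zha12}. The link between secret sharing and approximate degree is from \cite{BIVW16}, and our passage to communication is the method of \cite{She11,SZ09}. Fei, Minzer, and Wang \cite{FMW26} lift query lower bounds to multi-pass streaming by a different route, for constraint satisfaction problems.

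\section{Our Techniques: Secrets That a Flow Can Read}\label{sec:tech}

\subsection{Background on Existing Lower Bounds}

A classical algorithm that sees no cycle sees a forest. A hard instance is therefore one whose small trees look the same in the \yes{} and \no{} cases. Cycles appear once about $\sqrt n$ vertices have been explored. To go further, \cite{BRR24} nest several instances and count, level by level, the explored vertices that lie near a cycle.

\subsection{The Barrier: There Is No Explored Subgraph}

A quantum algorithm has no set of explored vertices, and neither does a party who holds half of the edges. What they have in common is that their acceptance probability is, exactly or after averaging, close to a bounded polynomial of low degree. Such a polynomial may involve every cycle in the graph, with coefficients that are exponentially large.

\subsection{Our Key Contribution: Suppliers and Their Composition}

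We work with vertex-disjoint paths, a problem equivalent to bipartite matching. Our basic object is a \emph{supplier}: a random network of size $m\polylog m$ that encodes an arbitrary string $z\in\{0,1\}^m$. Up to a small error, it delivers one unit of flow to its $i$-th port exactly when $z_i=1$. Yet polynomials of degree $m^{1/5}$ learn almost nothing about $z$. The supplier is thus a secret sharing scheme of high rate whose decoder is maximum flow.

Two ideas give its secrecy. First, the supplier has $\log m$ layers, and each layer doubles the size of the smallest tree whose probability depends on $z$. Second, we split the supplier into $q$ random pieces while keeping its degrees. This multiplies the probability of a subgraph by $q$ for each independent cycle. The expectation of a low-degree polynomial becomes, up to a tiny error, a low-degree polynomial in $q$. At $q=0$ only forests survive, and Markov's inequality compares $q=0$ with the real case $q=1$.

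To amplify, suppose that an instance of size about $n$ fools degree $k$. We split each input bit into XOR shares, spread the shares over about $k$ \emph{pages} of size about $n/k$, and hide each page behind its own suppliers. A distinguisher must now open about $k$ pages, at a cost of $(n/k)^{1/5}$ each. The new instance fools degree about $k(n/k)^{1/5}$, and a constant number of rounds reaches $n^{1-\delta}$.

Each supplier has a small error, and there are too many suppliers for a union bound. We give these errors a complex weight $\zeta$. The distinguishing advantage then vanishes to high order at $\zeta=0$, and the maximum principle bounds it at $\zeta=1$.

\section{Preliminaries}\label{sec:prelim}

Logarithms are base $2$, and hidden constants may depend on $\delta$.

\paragraph{Networks:} A \emph{network} $D$ is a directed acyclic graph with disjoint sets of \emph{sources}, which have no entering arcs, and \emph{sinks}, which have no leaving arcs. A set $U$ of its arcs are \emph{switches}. Its \emph{size} is its number of vertices and arcs. For $x\in\{0,1\}^U$, the network $D[x]$ keeps the switch $e$ exactly when $x_e=1$. Let $\varphi(D)$ be the maximum number of vertex-disjoint paths from sources to sinks. By Menger's theorem, it equals the minimum size of a \emph{separator}, a vertex set that meets all such paths.

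\begin{proposition}\label{prop:match}
For every network $D$ there are a bipartite graph $G$ with at most $2|V(D)|$ vertices, in which the switches are distinct edges, and a number $t$ with $\mu(G[x])=t+\varphi(D[x])$ for all $x$. There is also such a graph with maximum degree $3$ and $O(\mathrm{size}(D))$ vertices.
\end{proposition}
\begin{proof}
Give each source $v$ a left vertex $v^+$ and each sink $v$ a right vertex $v^-$. Give every other vertex both, joined by an edge, and let $M_0$ be the matching formed by these edges. Turn each arc $(u,v)$ into the edge $u^+v^-$. The $M_0$-augmenting paths are the source--sink paths, so we may take $t=|M_0|$.

For the second statement, first let the arcs that leave each vertex $v$ start at the leaves of a binary out-tree rooted at $v$. Treat the entering arcs symmetrically. Every source--sink path through one of these trees passes through $v$, so $\varphi$ does not change. All in-degrees and out-degrees are now at most $2$.
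\end{proof}

\paragraph{Polynomials:} A multilinear polynomial $P$ on a Boolean cube is \emph{bounded} if $|P|\le1$ on the whole cube. For a signed measure $\Delta$, write $\Delta(P)=\sum_x\Delta(x)P(x)$ and $\|\Delta\|=\sum_x|\Delta(x)|$. For distributions $\rho,\rho'$, define
\[
\adv_k(\rho,\rho')=\max\{|\rho(P)-\rho'(P)| : P\text{ is bounded and }\deg P\le k\}.
\]
The Hahn--Banach theorem gives the following dual form.

\begin{proposition}\label{prop:dual}
If $\adv_k(\rho,\rho')\le\eta$, then there is a signed measure $\Delta$ with $\|\Delta\|\le\eta$ such that $\rho-\rho'-\Delta$ vanishes on all polynomials of degree at most $k$.
\end{proposition}

\begin{proposition}\label{prop:markov}
Let $R$ be a real univariate polynomial of degree at most $K$, and let $Q\ge4K^2$ be a positive integer. If $|R(q)|\le B$ for $q=1,\dots,Q$, then $|R(1)-R(0)|\le4BK^2/Q$.
\end{proposition}
\begin{proof}
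Let $M=\max_{[0,Q]}|R|$. Markov's inequality for polynomials gives $|R'|\le2K^2M/Q\le M/2$ on $[0,Q]$. Every point of this interval is within distance $1$ of $\{1,\dots,Q\}$. Hence $M\le B+M/2$, so $M\le 2B$ and $|R'|\le4BK^2/Q$.
\end{proof}

\paragraph{Quantum tools:} We use two known facts.

\begin{proposition}[\cite{BBCMW01}]\label{prop:bbc}
The acceptance probability of a quantum algorithm that makes $T$ queries to a bit string is a polynomial of degree at most $2T$ in the bits.
\end{proposition}

\begin{proposition}[\cite{LS09}]\label{prop:ls}
If a quantum protocol with shared entanglement exchanges $c\ge1$ qubits, then its acceptance probability on inputs $(a,b)$ equals $\langle u_a,v_b\rangle$ for some vectors $u_a,v_b$ of norm $2^{O(c)}$.
\end{proposition}

\section{Table of Parameters}\label{sec:table}

The first part of the table describes the hierarchy. The second describes a supplier with $m$ ports and a constant integer $a\ge1$ that controls its error.

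\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|l|}
\hline
Parameter & Value & Meaning\\
\hline\hline
$g$ & $n/\polylog n$ & Gap between the \yes{} and \no{} cases.\\
$\beta_i$ & $(5/6)^i$ & Loss in the exponent at level $i$.\\
$k_i$ & $\lceil g^{1-\beta_i}\log g\rceil$ & Degree that level $i$ fools.\\
\hline\hline
$L$ & $\lceil\log m\rceil$ & Index of the last layer before the ports.\\
$\alpha$ & $L^{-a-2}$ & Probability of each finite class.\\
$s$ & $L^{-2a-4}$ & Probability that a vertex of class $\infty$ is a leak.\\
$d$ & $L^{2a+6}$ & Degree parameter; $ds=L^2$.\\
$\chi$ & $L^{8a+21}$ & Number of edge colors; $\chi=d^2\alpha^{-3}L^{a+3}$.\\
$W$ & power of $2$ in $[4m/\alpha,8m/\alpha)$ & Number of vertices in a layer.\\
$p$ & $d/(\chi W)$ & Base edge probability; $p/\alpha\le1/W$.\\
$\kappa$ & $\lfloor m^{1/5}\rfloor$ & Degree that the supplier fools.\\
$K$ & $\kappa L^2$ & Truncation order.\\
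$Q$ & $\lfloor m^{1/2}\rfloor$ & Largest number of pieces.\\
\hline
\end{tabular}
\end{center}

\section{Input Distribution and its Characteristics}\label{sec:input}

We write $\theta=1$ for \yes{} and $\theta=0$ for \no. The following is our main lemma.

\begin{lemma}\label{lem:main}
For each fixed $i\ge0$ there is an integer $C_i\ge2$ with the following property. For all large integers $g$ there are a network $D_i$, a number $t_i$, and distributions $\D^i_0,\D^i_1$ on the settings of its switches such that:
\begin{enumerate}
\item[(a)] $D_i$ has size at most $g\log^{C_i}g$;
\item[(b)] $\E_{x\sim\D^i_\theta}\big|\varphi(D_i[x])-t_i-\theta g\big|=o(g)$ for $\theta=0,1$;
\item[(c)] $\adv_{k_i}(\D^i_0,\D^i_1)=o(1)$.
\end{enumerate}
\end{lemma}

The proof is by induction on $i$. This section gives the construction and proves (a) and (b). Section~\ref{sec:indist} proves (c).

\subsection{Base Level of the Hierarchy}

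Let $D$ be a network with switch set $U$, and let $J\ge1$. We form a network $D^{\oplus J}$ without switches. Replace each switch $e=(u,u')$ by \emph{share vertices} $(e,j,\tau,b)$, for $j\in[J]$ and $\tau,b\in\{0,1\}$, with the arcs
\[
u\to(e,1,0,b),\qquad (e,j,\tau,b)\to(e,j+1,\tau\oplus b,b'),\qquad (e,J,\tau,b)\to u'\ \text{ if }\tau\oplus b=1.
\]
Here $b'$ ranges over $\{0,1\}$. Given \emph{shares} $\sigma\in\{0,1\}^{U\times[J]}$, let $Z(\sigma)$ be the set of share vertices $(e,j,\tau,b)$ with $b\ne\sigma_{e,j}$. Once these are deleted, the coordinate $\tau$ of a path from $u$ records the running parity of the shares. This gives:

\begin{observation}\label{obs:xor}
$|Z(\sigma)|=2J|U|$, and $\varphi(D^{\oplus J}-Z(\sigma))=\varphi(D[x])$ where $x_e=\bigoplus_j\sigma_{e,j}$.
\end{observation}

To build $D_0$, start with $g$ disjoint switches, each from a source to a sink, and apply this operation with $J=k_0+1$. Then make every arc that enters a share vertex a switch. Under $\D^0_\theta$, draw uniformly random bits $\sigma_1,\dots,\sigma_J$ with parity $\theta$, and turn on the arcs entering $(e,j,\tau,b)$ exactly when $b=\sigma_j$. The size is $O(g\log g)$ and the value is always $\theta g$. Any $k_0$ switches depend on at most $k_0$ of the bits $\sigma_j$, so their distribution does not depend on $\theta$. This proves Lemma~\ref{lem:main} for $i=0$.

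\subsection{Deleting Vertices with Flow}

\begin{definition}[Supplier]
A \emph{supplier} is a network with no sinks and with $m$ designated non-source vertices, its \emph{ports}, which have no leaving arcs. The \emph{error} of a setting of its switches with respect to $z\in\{0,1\}^m$ is the least $r$ such that:
\begin{itemize}
\item all but at most $r$ of the ports with $z_i=1$ are reached from sources by vertex-disjoint paths; and
\item some set of at most $r$ vertices meets every path from a source to a port with $z_i=0$.
\end{itemize}
\end{definition}

The error is never more than $m$. Let $X$ be a set of vertices of a network, none of them a source or a sink. To \emph{guard} $X$, we add two suppliers. Each $v\in X$ receives an arc from its own port of the first supplier. The second supplier has all its arcs reversed, so that its sources become sinks, and $v$ sends an arc to its own port there. For a set $Z$, the \emph{secret} of both suppliers is the indicator vector of $Z\cap X$, with zeros at unused ports. Errors of a reversed supplier are measured before reversal.

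\begin{lemma}\label{lem:guard}
Let $D$ be a network without switches. Obtain $D'$ by guarding several disjoint sets, and let $Z$ be a subset of their union. If the errors of the suppliers under a setting $y$ sum to $r$, then
\[
\big|\varphi(D'[y])-|Z|-\varphi(D-Z)\big|\le r.
\]
\end{lemma}
\begin{proof}
All but at most $r$ vertices $v\in Z$ are served by both of their suppliers. Each of them lies on a path from a source of one supplier, through $v$, to a sink of the other. These paths are disjoint from one another and from $D-Z$. This proves the lower bound.

For the upper bound, take the union of $Z$, a minimum separator of $D-Z$, and the blocking sets of all suppliers. Consider a source--sink path that avoids this union. If it starts in a supplier, it enters $D$ at a vertex outside $Z$, and so it passes a port with $z_i=0$. The blocking set rules this out. For the same reason it does not end in a reversed supplier. A path can meet a supplier in no other way, so it lies in $D-Z$, a contradiction.
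\end{proof}

\subsection{The Supplier}\label{sec:supplier}

Fix a constant integer $a\ge1$, a large $m$, and a secret $z\in\{0,1\}^m$. The parameters are those of Section~\ref{sec:table}. We describe a random layered graph, and then route its edges through a fixed sparse network.

\paragraph{Vertex set:} The layers $V_0,\dots,V_L$ have $W$ vertices each, and $V_{L+1}$ consists of the $m$ ports. Each vertex $v\in V_\ell$ has a \emph{class} $c(v)$ in the ordered set $\mathcal K_\ell=\{0<1<\dots<\ell<\infty\}$. For $\ell\le L$, let $w_\ell$ be the distribution on $\mathcal K_\ell$ that gives probability $\alpha$ to each finite class. Classes are chosen independently:
\begin{itemize}
\item In $V_0$, a fixed set of $\lceil\alpha W\rceil$ vertices has class $0$. These are the sources. The others have class $\infty$.
\item In $V_\ell$, for $1\le\ell\le L$, the class is drawn from $w_\ell$.
\item Port $i$ takes each of the classes $0,\dots,L$ with probability $\alpha$. With the remaining probability it takes class $L+1$ if $z_i=1$, and class $\infty$ if $z_i=0$.
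\end{itemize}

Each $v\in V_\ell$ with $\ell\ge1$ also has a \emph{profile} $\pi_v$, a distribution on $\mathcal K_{\ell-1}$ that says where its entering edges come from. Let $\one_j$ be the point mass at $j$, and let $\lambda_\ell=s(1-\ell\alpha)/\alpha\in[0,1]$. Independently for each $v$, set
\[
\pi_v=\begin{cases}
\one_{c(v)} & \text{if }c(v)\le\ell-2,\\
(1-\lambda_\ell)\one_{\ell-1}+\lambda_\ell\one_\infty & \text{if }c(v)=\ell-1,\\
s\one_{\ell-1}+(1-s)\one_\infty & \text{if }c(v)=\ell,\\
\one_{\ell-1}\text{ with probability }s,\text{ and }\one_\infty\text{ otherwise} & \text{if }c(v)=\infty.
\end{cases}
\]
A vertex of class $\infty$ with profile $\one_{\ell-1}$ is a \emph{leak}.

\begin{observation}\label{obs:mean}
Let $v\in V_\ell$ with $1\le\ell\le L+1$. For every $z$:
\begin{enumerate}
\item[(i)] the classes $\ell$ and $\infty$ have the same mean profile, and their profiles are supported on $\{\ell-1,\infty\}$;
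\item[(ii)] $\E\pi_v=w_{\ell-1}$;
\item[(iii)] for $r\le\ell-1$, the profile $\pi_v$ is supported on classes $\ge r$ if $c(v)\ge r$, and on classes $<r$ otherwise.
\end{enumerate}
\end{observation}
\begin{proof}
Parts (i) and (iii) can be read off the definition. For (ii), the classes $\ell$ and $\infty$ have total probability $1-\ell\alpha$. So $\E\pi_v(\ell-1)=\alpha(1-\lambda_\ell)+(1-\ell\alpha)s=\alpha$. Each smaller class also has mean weight $\alpha$, and the rest of the weight is on $\infty$.
\end{proof}

\paragraph{Edge set:} A \emph{potential edge} is a triple $(u,v,\gamma)$ with $u\in V_{\ell-1}$, $v\in V_\ell$, and a color $\gamma\in[\chi]$. Its weight is
\[
\omega(u,v)=\frac{\pi_v(c(u))}{w_{\ell-1}(c(u))}\le\frac1\alpha.
\]
Given the classes and profiles, each potential edge is \emph{present} independently with probability $p\,\omega(u,v)$.

\paragraph{Routing:} Name the vertices of each layer by distinct strings of $h=\log W$ bits. For each $\ell\in[L+1]$ and each color $\gamma$, add a butterfly with vertices $(\ell,\gamma,j,x)$, where $0\le j\le h$ and $x\in\{0,1\}^h$. The \emph{route} of $(u,v,\gamma)$ starts at $u$, visits
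\[
(\ell,\gamma,j,\ v_1\cdots v_j\,u_{j+1}\cdots u_h)\qquad\text{for }j=0,\dots,h,
\]
and ends at $v$. The arcs of the supplier are the arcs of all these routes, and all of them are switches. A switch is on exactly when it lies on the route of a present edge. Let $\rho_z$ be the resulting distribution on settings.

The network itself does not depend on $z$, and its size is $O(L^2\chi W)=m\polylog m$. Each butterfly vertex lies on at most $W$ routes, and hence so does each switch.

\begin{lemma}\label{lem:error}
For every $z$, the expected error under $\rho_z$ is at most $m/L^a$.
\end{lemma}
\begin{proof}
We first count three kinds of defects. The expected number of ports of class at most $L$ is $(L+1)\alpha m$. The expected number of leaks is at most $(L+1)Ws$. A \emph{collision} is a butterfly vertex together with two present edges whose routes contain it. The expected number of collisions is
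\[
O(L^2\chi W)\cdot W^2\cdot(p/\alpha)^2=O\!\left(\frac{L^2d^2m}{\chi\alpha^3}\right).
\]
All three quantities are $O(m/L^{a+1})$.

\emph{Blocking.} Delete the leaks, the butterfly vertices of collisions, and the ports of class at most $L$. Each remaining butterfly vertex lies on the route of at most one present edge. So a remaining path from a source to a port is a concatenation of routes of present edges. If $(u,v,\gamma)$ is present, $c(u)$ is finite, and $v$ is not a leak, then $c(v)$ is finite. The path therefore ends at a port of class $L+1$, and such a port has $z_i=1$.

\emph{Delivery.} Call the vertices of class $\ell$ in $V_\ell$ the \emph{front} of that layer. By the Chernoff bound, with probability $1-O(Le^{-m/2})$ the fronts of $V_0,\dots,V_L$ all have at least $\alpha W/2\ge2m$ vertices. Fix classes and profiles with this property.

Grow disjoint paths backwards from the ports of class $L+1$, one layer at a time. For each current endpoint in the front of $V_\ell$, look for a present edge from an unused vertex in the front of $V_{\ell-1}$. There are at least $\alpha W/4$ such vertices. Each offers $\chi$ unexamined potential edges, present with probability $ps/\alpha$ each. The step fails with probability at most $e^{-ds/4}=e^{-L^2/4}$, in which case we abandon the path.

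Finally, discard the paths that contain an edge involved in a collision; there are at most two for each collision. The routes of the surviving paths are vertex-disjoint and start at sources. In total the expected error is $O(m/L^{a+1})$.
\end{proof}

\subsection{The Recursive Hierarchy}\label{sec:rec}

Suppose that level $i$ has been built, and let $U$ be its set of switches. Put
\[
N=\lceil g\log^{C_i}g\rceil,\qquad k=k_i,\qquad J=\lceil4\log N\rceil,\qquad m=\lceil8N/k\rceil.
\]
Since $C_i\ge2$, we have $N/k\ge g^{\beta_i}$, and so $\log m=\Theta(\log g)$. Given functions $h_1,\dots,h_J:U\to[k]$, we place the share $(e,j)$ on the \emph{page} $(j,h_j(e))$. There are $Jk$ pages.

\begin{claim}\label{clm:pages}
The functions can be chosen so that every page holds at most $2N/k$ shares, and every set of at most $k/2$ pages holds all $J$ shares of at most $k$ switches.
\end{claim}
\begin{proof}
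Choose them uniformly at random. By the Chernoff bound, the first property fails with probability at most $Jk\,e^{-N/(3k)}=o(1)$. A fixed set of $\lfloor k/2\rfloor$ pages holds all shares of a given switch with probability at most $2^{-J}\le N^{-4}$, independently across switches. So it does this for more than $k$ switches with probability at most $N^{-3(k+1)}$. There are at most $(Jk)^{k/2}\le N^k$ such sets of pages.
\end{proof}

To form $D_{i+1}$, start with $D_i^{\oplus J}$. For each page, guard its at most $m$ share vertices by two suppliers from Section~\ref{sec:supplier}, with $a=C_i+2$. The distribution $\D^{i+1}_\theta$ is sampled in three steps:
\begin{enumerate}
\item Draw $x\sim\D^i_\theta$.
\item Independently for each $e\in U$, draw uniformly random shares $\sigma_{e,1},\dots,\sigma_{e,J}$ with parity $x_e$.
\item Take $Z=Z(\sigma)$, and set each supplier independently according to $\rho_z$, where $z$ is its secret.
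\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:main}(a) and (b) for level $i+1$]
The size is $O(JN)+2Jk\cdot m\polylog m=g\polylog g$. By Lemma~\ref{lem:error}, the expected sum of the errors is at most
\[
2Jk\cdot m/L^a=O(JN/\log^{C_i+2}g)=O(g/\log g).
\]
By Observation~\ref{obs:xor} and Lemma~\ref{lem:guard}, the new value differs from $2J|U|+\varphi(D_i[x])$ by at most this sum. So (b) holds with $t_{i+1}=t_i+2J|U|$.
\end{proof}

\section{Indistinguishability of the \yes{} and \no{} distributions}\label{sec:indist}

We first study a single supplier. For a set $F$ of potential edges, let
\[
t_z(F)=\E\prod_{(u,v,\gamma)\in F}\omega(u,v),
\]
where the expectation is over classes and profiles. We view $F$ as an undirected multigraph, so two colors on the same pair form a cycle. Let $\cyc(F)$ be its number of edges, minus its number of vertices, plus its number of components.

\subsection{Warm-Up: Small Trees Carry No Information}

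\begin{lemma}\label{lem:tree}
If $F$ is a forest whose components each have fewer than $2^{L+1}$ vertices, then $t_z(F)$ does not depend on $z$.
\end{lemma}
\begin{proof}
The quantity $t_z$ factors over components, so assume that $F$ is a tree. It suffices to show that changing one bit $z_i$ has no effect. This is clear unless port $i$ lies in $F$, so root $F$ at that port.

\emph{Messages.} We average over the vertices from the leaves upward. Consider $v\in V_\ell$. Each child in $V_{\ell-1}$ contributes a factor $\langle\pi_v,f\rangle=\sum_j\pi_v(j)f(j)$, for a function $f$ on $\mathcal K_{\ell-1}$. Each child in $V_{\ell+1}$ contributes a factor $\psi(c(v))$, for a function $\psi$ on $\mathcal K_\ell$. We call these functions \emph{messages}, and write $\Phi_v$ for the product of the factors. For $\ell\ge1$, the message of $v$ to its own parent is
\[
f_v(j)=\E[\Phi_v\mid c(v)=j]\qquad\text{or}\qquad\psi_v(j)=\frac{\E[\pi_v(j)\,\Phi_v]}{w_{\ell-1}(j)},
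\]
according to whether the parent lies in $V_{\ell+1}$ or in $V_{\ell-1}$. For $\ell=0$ it is $f_v(j)=\one[c(v)=j]\,\Phi_v/w_0(j)$. At the root, $t_z(F)=\E\Phi_v$.

Call a message \emph{$r$-flat} if it is constant on the classes $j\ge r$, including $\infty$. Every function on $\mathcal K_\ell$ is $r$-flat for $r>\ell$. We claim that, for every $z$ and every $r\ge1$, a subtree with fewer than $2^r$ vertices sends an $r$-flat message.

\emph{Induction.} Let the subtree have root $v\in V_\ell$. By induction on its size, all messages that $v$ receives are $r$-flat. At most one child has $2^{r-1}$ or more vertices in its subtree, so all but at most one of these messages are $(r-1)$-flat. If $r>\ell$ there is nothing to prove. Two cases remain.
\begin{itemize}
\item $r\le\ell-1$. By Observation~\ref{obs:mean}(iii), $\Phi_v$ takes one fixed value $\Phi$ whenever $c(v)\ge r$. So $f_v$ is $r$-flat. For $j\ge r$, the inequality $\pi_v(j)>0$ forces $c(v)\ge r$. Hence $\psi_v(j)=\Phi\cdot\E\pi_v(j)/w_{\ell-1}(j)=\Phi$, by Observation~\ref{obs:mean}(ii).
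\item $r=\ell$. The message $\psi_v$ is a function on $\mathcal K_{\ell-1}$, so it is $r$-flat. For $f_v$, suppose that $c(v)\in\{\ell,\infty\}$. The factors $\psi(c(v))$ are the same for both classes. The profile is supported on $\{\ell-1,\infty\}$, so all but at most one of the factors $\langle\pi_v,f\rangle$ are constants. Thus $\Phi_v$ is the same affine function of $\pi_v$ for both classes. They have the same mean profile, so $f_v(\ell)=f_v(\infty)$.
\end{itemize}

Now apply the computation of the second case at the root, with $r=\ell=L+1$. It shows that the classes $L+1$ and $\infty$ give the same conditional expectation of $\Phi_v$. Changing $z_i$ only moves probability between these two classes.
\end{proof}

\subsection{Low-Degree Polynomials Cannot Use Cycles}

\begin{lemma}\label{lem:secret}
For all $z,z'\in\{0,1\}^m$, we have $\adv_\kappa(\rho_z,\rho_{z'})\le m^{-1/20}$.
\end{lemma}
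\begin{proof}
For an integer $q\in[Q]$, define a variant $\rho_{z,q}$ of the supplier. Assign each vertex of the layers independently and uniformly to one of $q$ pieces. A potential edge is present with probability $q\,p\,\omega(u,v)\le q/W\le1$ if its endpoints lie in the same piece, and is absent otherwise. Then $\rho_{z,1}=\rho_z$. Averaging over the pieces gives
\begin{equation}\label{eq:moment}
\Pr[\text{all edges of }F\text{ are present}]=p^{|F|}\,q^{\cyc(F)}\,t_z(F).
\end{equation}

Let $P$ be a bounded polynomial of degree at most $\kappa$ in the switch bits $y_e$. Write
\[
P=\sum_{|A|\le\kappa}c_A\prod_{e\in A}(1-y_e).
\]
M\"obius inversion gives $|c_A|\le2^{|A|}$. There are $m\polylog m$ switches, so $\sum_A|c_A|\le2^{2\kappa L}$.

Let $E_A$ be the set of potential edges whose routes use a switch of $A$, so that $|E_A|\le\kappa W$. Let $X_A$ be the number of these that are present. The monomial of $A$ equals $\one[X_A=0]$, and the Bonferroni inequalities give
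\begin{equation}\label{eq:bonf}
\Big|\one[X_A=0]-\sum_{j<K}(-1)^j\binom{X_A}{j}\Big|\le\binom{X_A}{K}.
\end{equation}

To bound the expectation of the right side, list $K$ edges of $E_A$ one at a time. There are at most $\kappa W$ choices for an edge that closes no cycle. An edge that closes a cycle joins two vertices that were already used. There are at most $4K^2\chi$ choices for it, and it contributes a factor $q$ to \eqref{eq:moment}. We have $4K^2\chi Q\le m^{9/10}\polylog m\le W$ and $p/\alpha\le1/W$. Therefore
\[
\E\binom{X_A}{K}\le\frac1{K!}\Big(\frac p\alpha\big(\kappa W+4K^2\chi q\big)\Big)^K\le\frac{(2\kappa)^K}{K!}\le2^{-K}.
\]

Now define a polynomial in $q$ of degree less than $K$:
\[
R_z(q)=\sum_Ac_A\sum_{F\subseteq E_A,\ |F|<K}(-p)^{|F|}\,q^{\cyc(F)}\,t_z(F).
\]
By \eqref{eq:moment} and \eqref{eq:bonf}, every $q\in[Q]$ satisfies $|\rho_{z,q}(P)-R_z(q)|\le2^{2\kappa L-K}\le1/m$. So $R=R_z-R_{z'}$ has absolute value at most $3$ on $[Q]$.

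Only forests contribute to $R_z(0)$, and their components have at most $K\le2^L$ vertices. Lemma~\ref{lem:tree} gives $R(0)=0$. By Proposition~\ref{prop:markov},
\[
|\rho_z(P)-\rho_{z'}(P)|\le|R(1)|+2/m\le12K^2/Q+2/m\le m^{-1/20}.\qedhere
\]
\end{proof}

\subsection{Small Errors in Many Blocks Do Not Add Up}

The next lemma will be used twice, so we state it in general terms. There are $B$ disjoint blocks of bits. Block $j$ has a secret $z_j$ from a finite set and is drawn from a distribution $\rho_j(z_j)$. Given the secrets, the blocks are independent. Let $\widehat\Lambda$ denote the distribution of all the bits when the secrets are drawn from $\Lambda$.

\begin{lemma}\label{lem:comp}
Let $\kappa,T\ge1$ be integers, and let $\Lambda_0,\Lambda_1$ be distributions on the secrets. Suppose that:
\begin{itemize}
\item $\adv_\kappa(\rho_j(z),\rho_j(z'))\le\eta$ for every block $j$ and all secrets $z,z'$;
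\item for some signed measure $\Gamma$ with $\|\Gamma\|\le\xi$, the measure $\Lambda_1-\Lambda_0-\Gamma$ vanishes on every function of at most $2T$ secrets.
\end{itemize}
Then $\adv_{T\kappa}(\widehat\Lambda_0,\widehat\Lambda_1)\le\xi+(2+\xi)\,e^{3B\eta}\,2^{-T}$.
\end{lemma}
\begin{proof}
For each block, fix one secret and let $\nu_j$ be its distribution. Proposition~\ref{prop:dual} gives signed measures $\Delta_j(z)$ of norm at most $\eta$ such that $\rho_j(z)-\nu_j-\Delta_j(z)$ vanishes in degree at most $\kappa$.

Let $\Sigma=\Lambda_1-\Lambda_0-\Gamma$, and let $P$ be bounded with degree at most $T\kappa$. For a complex number $\zeta$, put
\[
H(\zeta)=\sum_{z_1,\dots,z_B}\Sigma(z_1,\dots,z_B)\,\Big(\bigotimes_{j=1}^B\big(\rho_j(z_j)+(\zeta-1)\Delta_j(z_j)\big)\Big)(P).
\]
This is a polynomial in $\zeta$. The value $H(1)$ is within $\xi$ of $\widehat\Lambda_1(P)-\widehat\Lambda_0(P)$. On the circle $|\zeta|=2$,
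\[
|H(\zeta)|\le(2+\xi)(1+3\eta)^B\le(2+\xi)e^{3B\eta}.
\]

We claim that $\zeta^{T+1}$ divides $H$. Consider one monomial $\prod_jM_j$ of $P$, where $M_j$ is its part in block $j$. Call block $j$ \emph{heavy} if $\deg M_j>\kappa$. Fewer than $T$ blocks are heavy. The factor of any other block is
\[
\nu_j(M_j)+\zeta\,\Delta_j(z_j)(M_j),
\]
whose constant term does not depend on the secret. So for $r\le T$, the coefficient of $\zeta^r$ in the product of all factors is a sum of terms, each depending on the secrets of the heavy blocks and of at most $r$ other blocks. The measure $\Sigma$ vanishes on each such term, which proves the claim.

The maximum principle applied to $H(\zeta)/\zeta^{T+1}$ now gives $|H(1)|\le2^{-T}(2+\xi)e^{3B\eta}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(c) for level $i+1$]
Use the notation of Section~\ref{sec:rec}. The blocks are the $B=2Jk$ suppliers. Lemma~\ref{lem:secret} gives the first hypothesis of Lemma~\ref{lem:comp}, with $\eta=m^{-1/20}$.

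By induction and Proposition~\ref{prop:dual}, there is a signed measure $\Delta$ of norm $\xi=o(1)$ such that $\D^i_1-\D^i_0-\Delta$ vanishes on all functions of at most $k$ switches. Let $\Lambda_0,\Lambda_1,\Gamma$ be the images of $\D^i_0,\D^i_1,\Delta$ under the random map from $x$ to the secrets. This map does not increase norms.

Take $T=\lfloor k/4\rfloor$. The secrets of $2T$ suppliers are determined by the shares on at most $k/2$ pages. Any proper subset of the shares of a switch is uniformly distributed. By Claim~\ref{clm:pages}, the distribution of these secrets given $x$ therefore depends on a fixed set of at most $k$ bits of $x$. This gives the second hypothesis.

Since $3B\eta=6Jk\,m^{-1/20}=o(T)$ and $T\to\infty$, the advantage in degree $T\kappa$ is $o(1)$. Finally, $m\ge g^{\beta_i}$, so for large $g$,
\[
T\kappa\ge\tfrac1{10}\,g^{1-\beta_i}\log g\cdot g^{\beta_i/5}\ge\lceil g^{1-5\beta_i/6}\log g\rceil=k_{i+1}.\qedhere
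\]
\end{proof}

\section{From Polynomials to Queries and Communication}\label{sec:models}

We now prove Theorem~\ref{thm:main}. Assume $\delta<1$, and fix $i$ with $\beta_i\le\delta/4$. Write $D=D_i$, $\D_\theta=\D^i_\theta$, $k=k_i$, and $N=\lceil g\log^{C_i}g\rceil$, and let $U$ be the set of switches.

Each graph below has $g\polylog g$ vertices. Given $n$, take $g=\lfloor n/\log^{C-1}n\rfloor$ for a large constant $C$, and pad the graph to $n$ vertices with isolated ones. Then $k\ge n^{1-\delta/2}$, and the permitted error $n/\log^Cn$ is $o(g)$.

In each case the matching size will be $t+\theta g\pm o(g)$ with probability $1-o(1)$, for a known $t$. We make the estimator accept when its output exceeds $t+g/2$. Its acceptance probabilities for $\theta=0$ and $\theta=1$ then differ by at least $1/3-o(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Apply the bounded-degree form of Proposition~\ref{prop:match} to $D$. An adjacency list query can be answered with $O(1)$ queries to the switch bits. By Proposition~\ref{prop:bbc}, an algorithm with $o(k)$ queries gives a bounded polynomial of degree $o(k)$ with constant advantage. This contradicts Lemma~\ref{lem:main}(c).
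\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We add one more level, using a dense supplier with $M=\lceil N^2(\log g)/g\rceil\ge N$ sources. Each port has a switch from every source. If $z_j=0$, all switches into port $j$ are off. If $z_j=1$, a single uniformly random one is on.

Take $D^{\oplus1}$, whose shares are the bits $x_e$ themselves, and guard all of its $4|U|$ share vertices with two such suppliers. The error of a supplier is at most the number of pairs of ports that choose the same source. Its expectation is $O(N^2/M)=o(g)$. By Observation~\ref{obs:xor} and Lemma~\ref{lem:guard}, the gap is preserved. The network has $O(M)=g\polylog g$ vertices. We apply the first form of Proposition~\ref{prop:match}, so that the switches are entries of the adjacency matrix and all other entries are fixed.

Let each block consist of the $M$ switches at one port. There are $B\le8N$ blocks. Put $\kappa=\lfloor\sqrt k/50\rfloor$. For a bounded polynomial of degree at most $\kappa$ on one block, its average over settings of Hamming weight $q$ is a polynomial in $q$ of degree at most $\kappa$ \cite{MP69}. This average is bounded by $1$ on $\{0,\dots,M\}$. Proposition~\ref{prop:markov} bounds the advantage between the two secrets of a block by
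\[
\eta=4\kappa^2/M\le k/(625N).
\]

Each secret is a function of one bit of $x$. So Lemma~\ref{lem:main}(c) and Proposition~\ref{prop:dual} give the second hypothesis of Lemma~\ref{lem:comp}, with $T=\lfloor k/2\rfloor$ and $\xi=o(1)$. Since $3B\eta\le k/25$, the advantage in degree $T\kappa=\Omega(k^{3/2})$ is $o(1)$. By Proposition~\ref{prop:bbc}, the algorithm needs $\Omega(k^{3/2})\ge n^{3/2-\delta}$ queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $r=4\lceil\log N\rceil$. For each switch $e=(u,u')$, Alice holds bits $a_0,\dots,a_r$ and Bob holds bits $b_1,\dots,b_r$. They encode
\[
x_e=a_0\oplus a_1b_1\oplus\dots\oplus a_rb_r.
\]
Replace $e$ by vertices $(j,\tau)$ for $0\le j\le r$ and $(j,\tau,\tau')$ for $1\le j\le r$, where $\tau,\tau'\in\{0,1\}$. Alice has the arcs
\[
u\to(0,a_0),\qquad(j-1,\tau)\to(j,\tau,a_j),\qquad(r,1)\to u'.
\]
Bob has the arcs $(j,\tau,\tau')\to(j,\tau\oplus\tau'b_j)$. This gadget joins $u$ to $u'$ exactly when $x_e=1$. Regard all possible such arcs as switches, apply the bounded-degree form of Proposition~\ref{prop:match}, and give the fixed edges to Alice. The matching size is a fixed number plus $\varphi(D[x])$.

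Suppose that a protocol exchanges at most $k$ qubits. Let $A(a,b)$ be its acceptance probability on the parties' full inputs. For uniformly random inputs, $x$ is uniform. Define $P(x)=\E[A(a,b)\mid x]\in[0,1]$. Then $\D_1(P)-\D_0(P)\ge1/3-o(1)$.

For $S\subseteq U$, the Fourier coefficient of $P$ is
\[
\widehat P(S)=\E_{a,b}\Big[A(a,b)\prod_{e\in S}(-1)^{x_e}\Big].
\]
Normalize the spectral norm of a matrix by dividing by the square root of its number of entries. The sign matrix of one gadget is a Hadamard matrix stacked on its negation, so its normalized norm is $2^{-r/2}\le N^{-2}$. The matrix $\prod_{e\in S}(-1)^{x_e}$ is a tensor product of $|S|$ of these with all-ones matrices, so its normalized norm is at most $N^{-2|S|}$. Proposition~\ref{prop:ls} and the Cauchy--Schwarz inequality give $|\widehat P(S)|\le2^{O(k)}N^{-2|S|}$. Therefore
\[
\sum_{|S|>k}|\widehat P(S)|\le2^{O(k)}\sum_{j>k}N^{-j}=o(1).
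\]
So $P$ is uniformly within $o(1)$ of its truncation to degree $k$. After rescaling by $1-o(1)$, the truncation is a bounded polynomial with constant advantage. This contradicts Lemma~\ref{lem:main}(c).
\end{proof}

\begin{remark}
For a small $\epsilon$, let $n_0=\lfloor2^{(2\epsilon)^{-1/C}}\rfloor$. For any $n\ge n_0$, take $\lfloor n/n_0\rfloor$ identical copies of the instance on $n_0$ vertices, padded with isolated vertices. An estimate within $\epsilon n$ gives an estimate within $2\epsilon n_0\le n_0/\log^Cn_0$ for one copy. So in the models of (ii) and (iii), the cost is at least $n_0^{1-\delta}=2^{(1/\epsilon)^{\Omega(1)}}$. The exponential dependence on $1/\epsilon$ in \cite{CR26} is thus necessary, up to the power of $1/\epsilon$, even for quantum algorithms and protocols.
\end{remark}

\end{document}
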